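\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\Rel{\mathsf{Rel}}
\def\Cay{\mathsf{Cay}}
\def\dist{\mathsf{dist}}
\def\view{\mathsf{view}}
\def\rise{\mathsf{rise}}

\title{On constant time labelling problems on trees and covering digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the distributed complexity of locally checkable labelling problems on trees is undecidable. No algorithm tells problems of complexity $O(1)$ in the LOCAL model from problems of complexity $\Theta(\log^* n)$, even for problems without input on $3$-regular trees. To a word in the generators of a finitely presented group we attach a problem that is solvable in constant time exactly when the word is trivial in the group. It follows that constant time solvability is $\Sigma^0_1$-complete and that the optimal constant has no computable bound. The proof rests on a sequence of covering digraphs between a tree and the Cayley digraph of the group, in which the relations are forced to close up only near the base vertex.
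\end{abstract}

\maketitle

\section*{Introduction}

Naor and Stockmeyer \cite{NS} introduced locally checkable labelling problems. In such a problem one labels a graph of bounded degree by a finite alphabet, and the labelling is correct when it is correct in every ball of a fixed radius. Colourings and maximal independent sets are examples. Complexity is measured in the LOCAL model \cite{Linial}: it is the distance to which a vertex of an $n$-vertex graph must look in order to choose its label. A problem has a finite description, so one can ask for an algorithm that reads the description and returns the complexity. For general graphs there is none. Constant time solvability is undecidable \cite{NS}, and so is the choice between local and global complexity on toroidal grids \cite{grids}. Both proofs draw the run of a Turing machine on a grid inside the network.

A tree contains no grid, and here the known results point the other way. The complexity is decidable on paths and cycles, even with inputs \cite{paths}, and on rooted regular trees without inputs \cite{rooted,regular}. On all trees of bounded degree the deterministic complexity is one of $O(1)$, $\Theta(\log^* n)$, $\Theta(\log n)$ and $\Theta(n^{1/j})$ \cite{CKP,CP,Chang,GRB}. One can decide whether it is $O(\log n)$ and, if it is not, find the exponent \cite{CP,Chang}. The classification is known to be EXPTIME-hard \cite{Chang}. Whether it is decidable on trees, and in particular whether constant time solvability is decidable, is a well-known open problem; see \cite{paths,regular,GRB}. We know of no earlier undecidability result for any of these classes.

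In this paper we answer both questions in the negative. Fix an odd number $\Delta\geq 3$, for example $\Delta=3$. Given a finitely presented group $\Gamma=\langle S\mid R\rangle$ and a word $w$ in its generators, we construct a problem $\Pi_w$ without input on $\Delta$-regular trees. It is always solvable in $O(\log^* n)$ rounds, and
\[
\Pi_w \text{ is solvable in } O(1) \text{ rounds}
\quad\Longleftrightarrow\quad
w=1 \text{ in } \Gamma
\]
(Theorem \ref{th:main}). By the Novikov--Boone theorem the left-hand side is undecidable (Corollary \ref{cor:undecidable}). The same is true for problems given by node and edge constraints, the form used in round elimination \cite{Brandt}.

Our construction is related to the work of Di, Ivanov, Mukoseev and Zhang \cite{DIMZ} on coverings of digraphs that keep short cycles closed. They show that the universal covering of this kind over a Cayley digraph is the Cayley digraph of the group defined by the short relations, and they use this to pass from path homology to group theory. We also use coverings to pass to group theory, here from distributed algorithms. A vertex cannot tell a graph from its covering, so the output of a constant time algorithm on a tree descends to the graphs that the tree covers. We turn this limitation into a test. An algorithm may claim that a relation $r$ fails at a vertex $x$, and the only evidence required is that $x$ and $x\cdot r$ receive different colours. If the instance descends to the Cayley digraph, such evidence cannot be produced. If the instance looks different from $x$ and from $x\cdot r$, it can be produced in constant time. The problem $\Pi_w$ asks the algorithm to connect each visible failure of $w$ to a failure of a relation. The cycles on which the undecidability depends thus lie in a quotient of the network. To obtain the lower bound we use coverings
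\[
Y_0\longrightarrow Y_1\longrightarrow Y_2\longrightarrow\dots\longrightarrow \Cay(\Gamma,S),
\]
where in $Y_D$ the relations close up within distance $D$ of the base vertex.

A second step removes the input. In odd degree a weak colouring can be found in constant time, so it may be demanded as part of the output. We construct regular graphs with loops whose structure can be read off from any weak colouring that descends to them. The algorithm is then forced to write down its own input.

Several ingredients are known, and we include their short proofs. The reduction to order-invariant algorithms and the weak colouring are due to Naor and Stockmeyer \cite{NS}. Covering arguments for anonymous networks go back to Angluin \cite{Angluin}. Graphs with loops and canonical orders on their universal coverings were used for lower bounds by G\"o\"os, Hirvonen and Suomela \cite{GHS}; for the order see also \cite{DS}. The word problem was used earlier to prove undecidability in a different model, that of wait-free tasks \cite{GK,HR}. Two questions are not settled here: whether $O(\log^* n)$ can be told from $\Theta(\log n)$, and whether constant time solvability is decidable for problems without input on regular trees of even degree.

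\tableofcontents

\section{\bf Locally checkable problems on trees}

\subsection{Problems and algorithms}

Throughout, $\Delta\geq 3$ is odd, $\TT$ is the infinite $\Delta$-regular tree, and $B_t$ is the rooted ball of radius $t$ in $\TT$. All trees have maximal degree at most $\Delta$. We write $B(v,t)$ for the ball of radius $t$ around a vertex $v$ of a tree, and we call it \emph{full} if it is isomorphic to $B_t$ as a rooted tree.

A \emph{problem} is a triple $\Pi=(\Sigma,\rho,\mathcal C)$, where $\Sigma$ is a finite set, $\rho\geq 1$ is an integer, and $\mathcal C$ is a set of isomorphism classes of $\Sigma$-labellings of the vertices of $B_\rho$. A $\Sigma$-labelling of a tree is a \emph{solution} if its restriction to every full ball of radius $\rho$ belongs to $\mathcal C$. These are the locally checkable problems without input on $\Delta$-regular trees, with the usual convention that nothing is required near vertices of smaller degree.

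We work in the deterministic LOCAL model. The vertices of an $n$-vertex tree carry distinct identifiers from $\{1,\dots,n^c\}$, where $c\geq 1$ is a fixed integer. An algorithm with $t(n)$ \emph{rounds} assigns to each vertex $v$ a label that depends only on $n$ and on the ball $B(v,t(n))$ with its identifiers. It solves $\Pi$ if the result is always a solution. We use two published facts about this model.
\begin{itemize}
\item A proper colouring with $\Delta+1$ colours can be found in $O(\log^* n)$ rounds \cite{Linial}.
\item A locally checkable problem that is solvable in $o(\log^* n)$ rounds on trees of bounded degree is solvable on them in $O(1)$ rounds \cite{GRB}.
\end{itemize}
The second fact serves only to replace ``not $O(1)$'' by ``$\Theta(\log^* n)$''.

\subsection{Order-invariant rules}

A \emph{rule} of radius $t$ is a map from the set of isomorphism classes of linearly ordered copies of $B_t$ to $\Sigma$. A rule and a linear order on the vertices of $\TT$ give a labelling of $\TT$. The rule is \emph{valid} for $\Pi$ if this labelling is a solution for every linear order. Validity can be tested by going through the finitely many orders on $B_{t+\rho}$.

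\begin{proposition}[{cf. \cite{NS}}]\label{prop:rule}
A problem is solvable in $t$ rounds for all $n$ if and only if it has a valid rule of radius $t$. In particular, this property is decidable for given $\Pi$ and $t$.
\end{proposition}
\begin{proof}
Take an algorithm with $t$ rounds and a number $n$. A subset $J\subseteq\{1,\dots,n\}$ with $|B_t|$ elements defines a rule: distribute $J$ over an ordered ball in increasing order and run the algorithm. The number of rules does not depend on $n$. By Ramsey's theorem, for large $n$ there is a subset $I$ with $|B_{t+\rho}|$ elements such that all $J\subseteq I$ define the same rule $\varphi$. Choose $n$ so that, in addition, $B_{t+\rho}$ is a ball in some $n$-vertex tree with all degrees equal to $1$ or $\Delta$.

Given an order on $\TT$ and a vertex $v$, identify $B(v,t+\rho)$ with this ball. Distribute $I$ over it in increasing order, and give the remaining identifiers to the other vertices. On $B(v,\rho)$ the algorithm agrees with $\varphi$, so the labelling of $B(v,\rho)$ by $\varphi$ belongs to $\mathcal C$. Hence $\varphi$ is valid.

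Conversely, let $\varphi$ be valid and let $T$ be a finite tree with identifiers. Complete $T$ to a copy of $\TT$ by attaching infinite trees at the vertices of degree less than $\Delta$. A vertex of the completion is specified by the nearest vertex of $T$ and an address in the attached trees, the address being empty for vertices of $T$. Order the vertices first by the identifier of the nearest vertex of $T$ and then by the address. For $v\in T$, the ordered ball of radius $t$ in the completion is determined by $B(v,t)\subseteq T$. So $\varphi$ can be applied in $t$ rounds, and it gives a solution.
\end{proof}

\subsection{Decorated graphs and their coverings}

Let $Q$ be a $\Delta$-regular graph, possibly infinite and possibly with loops and multiple edges. Every edge, including a loop, has two half-edges. A \emph{decoration} of $Q$ consists of an orientation of every edge and, at every vertex, a numbering of the half-edges by $1,\dots,\Delta$. These numbers are called \emph{ports}. Decorations lift along coverings.

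\begin{lemma}[{cf. \cite{GHS,DS}}]\label{lemma:order}
A decoration of $\TT$ defines a linear order on its vertices in which the comparison of two vertices depends only on the decoration along the path between them.
\end{lemma}
\begin{proof}
For distinct vertices $x,y$, let $\rise(x,y)$ be the following sum of signs along the path from $x$ to $y$. An edge contributes $+1$ if the path follows its orientation, and $-1$ otherwise. An inner vertex contributes $+1$ if the path enters it through a smaller port than it leaves, and $-1$ otherwise. The number of terms is odd, so $\rise(x,y)\neq 0$. Clearly $\rise(y,x)=-\rise(x,y)$.

For distinct $x,y,z$, consider
\[
\rise(x,y)+\rise(y,z)+\rise(z,x).
\]
All terms cancel except those at the median of $x,y,z$. If the median is one of the three vertices, a single sign remains. Otherwise the three remaining signs compare three different ports in cyclic order, so they are not all equal. In both cases the sum is $\pm1$, and its three summands cannot all be positive. Hence the relation $\rise(x,y)>0$ is a strict linear order.
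\end{proof}

\begin{corollary}\label{cor:descent}
Suppose that $\Pi$ is solvable in $t$ rounds. Let $Q$ be a connected decorated $\Delta$-regular graph and $p:\TT\to Q$ its universal covering. Then $\Pi$ has a solution on $\TT$ whose value at $v$ depends only on the isomorphism class of the decorated ball $B(v,t)$. In particular, this solution is constant on the fibres of $p$.
\end{corollary}
\begin{proof}
Apply the rule of Proposition \ref{prop:rule} to the order of Lemma \ref{lemma:order}. The deck transformations preserve the lifted decoration and act transitively on each fibre.
\end{proof}

\subsection{Weak colourings}

A colouring of the vertices of a tree is \emph{weak} if every vertex of degree $\Delta$ has a neighbour of another colour. Let $K$ be the finite set of sequences of length at most $\Delta$ with entries in $\{\mathsf{in},\mathsf{out}\}\times\{1,\dots,\Delta\}$.

\begin{lemma}[{cf. \cite{NS}}]\label{lemma:weak}
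A weak colouring with values in $K$ can be found in two rounds.
\end{lemma}
\begin{proof}
Orient each edge towards its larger identifier. At each vertex, number the edges in the order of the identifiers of the neighbours. Let the $i$-th entry of $\kappa(v)$ record the direction of the $i$-th edge at $v$ and the number $j(i)$ of this edge at its other end.

Suppose that $v$ has degree $\Delta$ and that all its neighbours have colour $\kappa(v)$. At the $i$-th neighbour, the edge numbered $j(i)$ has the opposite direction and has number $i$ at its other end. This neighbour has the same colour as $v$. Hence $j(j(i))=i$, and the edges numbered $i$ and $j(i)$ at $v$ have opposite directions. So $j$ is an involution without fixed points on $\{1,\dots,\Delta\}$, which is impossible for odd $\Delta$.
\end{proof}

\section{\bf Covering digraphs and relations}

\subsection{\textit{S}-digraphs}

Fix a set $S=\{s_1,\dots,s_k\}$ with $k\geq 1$, and put $S^{\pm}=S\cup S^{-1}$. A \emph{word} is a word in $S^\pm$, not necessarily reduced, and $|u|$ is its length. Fix a finite set $R$ of words that is closed under inversion, and let $\ell\geq 0$ be a bound for their lengths. We write $\Rel$ for the normal closure of $R$ in the free group $F(S)$ and set
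\[
\Gamma=F(S)/\Rel, \hspace{1cm} U=S^\pm\cup R.
\]

An \emph{$S$-digraph} is a set $X$ together with a partial bijection $x\mapsto x\cdot s$ for each $s\in S$. Its arrows are the pairs $(x,s)$ for which $x\cdot s$ is defined. The letter $s^{-1}$ acts by the inverse partial bijection, and for a word $u$ the vertex $x\cdot u$ is defined if all its letters can be applied in turn. If two words are equal in $F(S)$ and both are defined at $x$, then they lead to the same vertex. Distances in $X$ are measured without regard to the direction of arrows. We say that $X$ is \emph{complete} if all $x\cdot s^{\pm1}$ are defined. A \emph{marked} $S$-digraph is an $S$-digraph with a function $\alpha:X\to\{0,1\}$.

\subsection{Coverings between the tree and the Cayley digraph}

Complete $S$-digraphs are the coverings of the $S$-digraph with one vertex and $k$ loops. The connected pointed ones correspond to subgroups of $F(S)$: a subgroup gives the set of its right cosets. The trivial subgroup gives a tree, and $\Rel$ gives the Cayley digraph $\Cay(\Gamma,S)$; compare \cite[\S\S 3--4]{DIMZ}.

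For $D\geq 0$, let $\Rel_D$ be the subgroup of $F(S)$ generated by the elements $uru^{-1}$ with $r\in R$ and $|u|\leq D$. Then
\begin{equation}\label{eq:filtration}
\Rel_0\subseteq \Rel_1\subseteq\Rel_2\subseteq\dots,\hspace{1cm} \Rel=\bigcup_{D\geq 0}\Rel_D.
\end{equation}
Let $Y_D$ be the covering that corresponds to $\Rel_D$, with base vertex $o$. We mark it by setting $\alpha(o)=1$ and $\alpha(y)=0$ for $y\neq o$.

\begin{lemma}\label{lemma:Y}
In $Y_D$ we have $y\cdot r=y$ whenever $r\in R$ and $\dist(o,y)\leq D$. For a word $w$, we have $o\cdot w=o$ if and only if $w\in\Rel_D$.
\end{lemma}
\begin{proof}
The second statement is the definition of $Y_D$. For the first, write $y=o\cdot u$ with $|u|\leq D$ and apply the second statement to $uru^{-1}$.
\end{proof}

\subsection{Certificates}

Fix a word $w$. Let $X$ be a marked $S$-digraph and consider two functions
\[
\chi:X\to\{0,1,\dots,|U|\},\hspace{1cm} f:X\times S\to \ZZ/2.
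\]
We call a vertex $x$
\begin{itemize}
\item a \emph{source}, if $\alpha(x)=1$, the vertex $x\cdot w$ is defined, and $\alpha(x\cdot w)=0$;
\item an \emph{anchor}, if $x\cdot u$ is undefined for some $u\in U$, or if $\chi(x\cdot r)\neq\chi(x)$ for some $r\in R$;
\item \emph{calm}, if $x\cdot s$ is defined and $\chi(x\cdot s)=\chi(x)$ for all $s\in S^\pm$.
\end{itemize}
For a vertex $x$ that is not an anchor we put
\begin{equation}\label{eq:boundary}
\partial f(x)=\sum_{s\in S}\big(f(x,s)+f(x\cdot s^{-1},s)\big)\in\ZZ/2.
\end{equation}
The pair $(\chi,f)$ is a \emph{certificate} for $w$ if the following conditions hold at every vertex $x$.
\begin{description}
\item[\sf (C1)] If $x$ is not an anchor, then $\partial f(x)=1$ exactly when $x$ is a source.
\item[\sf (C2)] If $x$ is calm, then $f(x,s)=0$ for all $s\in S$.
\end{description}
One can think of $f$ as a flow modulo $2$ that leaves the sources and is absorbed by the anchors. Condition {\sf (C2)} prevents it from running to infinity through a region of constant colour.

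\subsection{Existence of local certificates}

\begin{proposition}\label{prop:existence}
Let $w\in\Rel$. Then there are a number $d$ and a procedure that gives a certificate for $w$ on every marked $S$-digraph, such that the values $\chi(x)$ and $f(x,s)$ depend only on the part of the marked $S$-digraph within distance $d$ of $x$.
\end{proposition}
\begin{proof}
Choose a word
\[
W=u_1r_1u_1^{-1}\cdots u_qr_qu_q^{-1},\hspace{1cm} r_i\in R,
\]
that is equal to $w$ in $F(S)$. Put $L=|W|$ and $N=L+|w|$. Let $X$ be a marked $S$-digraph. For $x\in X$, let $\view(x)$ be the function on words of length at most $N$ that sends $u$ to $\alpha(x\cdot u)$, or to a symbol $*$ if $x\cdot u$ is undefined. The number of possible views is finite and independent of $X$.

\emph{The colouring.} Say that $x$ and $x'$ are in conflict if $x'=x\cdot u$ for some $u\in U$ and $\view(x)\neq\view(x')$. Since $U$ is closed under inversion, this relation is symmetric. Each vertex is in conflict with at most $|U|$ others, and vertices with the same view are never in conflict. Go through the possible views in a fixed order. At each stage, give every vertex with the current view the least colour not yet used by a vertex in conflict with it. We obtain a function $\chi:X\to\{0,\dots,|U|\}$ such that
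\begin{equation}\label{eq:separation}
\view(x\cdot u)\neq \view(x)\quad\Longrightarrow\quad \chi(x\cdot u)\neq\chi(x)
\end{equation}
whenever $u\in U$ and $x\cdot u$ is defined. The number of stages is bounded, so $\chi(x)$ depends only on a bounded neighbourhood of $x$.

\emph{Every source $z$ has an anchor within distance $L$.} Suppose not. Then all words of length at most $L$ are defined at $z$, and so $z\cdot W=z\cdot w$. Put
\[
z_i=z\cdot u_1r_1u_1^{-1}\cdots u_ir_iu_i^{-1},\hspace{1cm} 0\leq i\leq q.
\]
Since $\alpha(z_0)=1$ and $\alpha(z_q)=0$, there is $i$ with $\alpha(z_{i-1})\neq\alpha(z_i)$. Let $x=z_{i-1}\cdot u_i$. Then
\[
x\cdot u_i^{-1}=z_{i-1},\hspace{1cm} (x\cdot r_i)\cdot u_i^{-1}=z_i,
\]
so the views of $x$ and $x\cdot r_i$ differ at the word $u_i^{-1}$. By \eqref{eq:separation}, $x$ is an anchor. Its distance from $z$ is at most $L$, a contradiction.

\emph{The flow.} Fix an order on the words of length at most $L$. For each source $z$, take the first of these words that leads from $z$ to an anchor, and consider the walk that it traces. Let $f(x,s)$ be the total number of times, modulo $2$, that these walks traverse the arrow $(x,s)$ in either direction. If $x\cdot s$ is undefined, put $f(x,s)=0$. Only sources within distance $L$ of $x$ contribute, so $f(x,s)$ is well defined and depends only on a bounded neighbourhood of $x$. Each walk contributes to $\partial f$ only at its two ends, and its last vertex is an anchor. This gives {\sf (C1)}.

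To check {\sf (C2)}, let $x$ be calm. By \eqref{eq:separation}, $\view(x\cdot s)=\view(x)$ for all $s\in S^\pm$. Thus $\view(x)$ takes the same value on the words $su$ and $u$ whenever $|u|<N$. By induction on the length,
\begin{equation}\label{eq:constant}
\alpha(x\cdot u)=\alpha(x)\quad\text{for all words $u$ with } |u|\leq N.
\end{equation}
If $f(x,s)\neq 0$, then $x$ lies on the walk of some source $z$, so $z=x\cdot u$ with $|u|\leq L$. Applying \eqref{eq:constant} to $u$ and $uw$ gives $\alpha(z)=\alpha(z\cdot w)$. This contradicts the definition of a source.
\end{proof}

\subsection{An obstruction to certificates}

\begin{proposition}\label{prop:obstruction}
Let $t\geq 0$ and $D=t+\ell$, and suppose that $w\notin\Rel_D$. Then $Y_D$ has no certificate $(\chi,f)$ for $w$ in which $\chi$ is constant on $\{y\mid \dist(o,y)>t\}$.
\end{proposition}
\begin{proof}
Suppose that such a certificate exists. We claim that there are no anchors. The digraph $Y_D$ is complete. Let $r\in R$. If $\dist(o,y)\leq D$, then $y\cdot r=y$ by Lemma \ref{lemma:Y}. If $\dist(o,y)>D$, then both $y$ and $y\cdot r$ are at distance more than $t$ from $o$. In both cases $\chi(y\cdot r)=\chi(y)$, which proves the claim.

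By Lemma \ref{lemma:Y} we have $o\cdot w\neq o$, so $o$ is the only source. Hence {\sf (C1)} gives $\partial f(o)=1$ and $\partial f(y)=0$ for $y\neq o$. Every vertex at distance more than $t+1$ from $o$ is calm, so $f$ has finite support by {\sf (C2)}. Summing \eqref{eq:boundary} over all vertices counts each value of $f$ twice. We obtain $1=0$ in $\ZZ/2$.
\end{proof}

\section{\bf \textit{S}-digraphs inside a regular tree}

\subsection{The \textit{S}-digraph of a coloured tree}

Put $m=3k+1$. Let $T$ be a tree and let $\kappa$ be an arbitrary colouring of its vertices by $K$. We define a marked $S$-digraph $X(T,\kappa)$ whose vertices are the vertices of $T$.

A vertex is \emph{thin} if it has degree $\Delta$ and exactly one of its neighbours has another colour. This neighbour is its \emph{mate}. Let $M(v)$ be the set of vertices joined to $v$ by a monochromatic path of length at most $m$, including $v$ itself. We call $v$ a \emph{tip} if all vertices of $M(v)$ are thin and their mates are either all thin or all not thin. A vertex that is not a tip is a \emph{bead} if exactly $\Delta-2$ of its neighbours are tips, and a \emph{joint} if exactly $\Delta-3$ of its neighbours are tips.

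For $1\leq c\leq m$, a \emph{$c$-link} is a path whose ends are joints and which has exactly $c$ inner vertices, all of them beads. We write $x\cdot[c]=y$ if $x$ and $y$ are the ends of a $c$-link and neither is an end of another $c$-link. Thus $[c]$ is a partial bijection equal to its own inverse. For $1\leq j\leq k$ we let $s_j$ act by the composite
\begin{equation}\label{eq:generator}
x\cdot s_j=x\cdot[1][2]\cdots[2j-2]\ [2k+1+j]\ [2j-1]\cdots[2][1].
\end{equation}
This is a partial bijection, and its inverse is given by the reversed sequence. Finally, we put $\alpha(x)=1$ if $x\cdot[2k+1]$ is defined, and $\alpha(x)=0$ otherwise.

\begin{lemma}\label{lemma:local}
Let $c_1=4k(m+1)+2$. For $s\in S^\pm$, the coloured ball $B(x,c_1)$ determines $\alpha(x)$ and whether $x\cdot s$ is defined. If $x\cdot s$ is defined, it lies in this ball and is determined by it.
\end{lemma}
\begin{proof}
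Being a tip is determined within distance $m+2$, and being a bead or a joint within distance $m+3$. A link has length at most $m+1$. So $x\cdot[c]$ is determined within distance $2(m+1)+(m+3)=3(m+1)+2$ of $x$. The composite \eqref{eq:generator} has at most $4k-2$ factors.
\end{proof}

\subsection{The regular graph of a marked \textit{S}-digraph}

Let $Y$ be a connected complete marked $S$-digraph. We first define a $3$-regular graph on the set $Y\times\{0,\dots,2k-1\}$ whose edges carry weights from $\{1,\dots,m\}$. For each $y\in Y$ it has
\begin{itemize}
\item an edge of weight $i$ between $(y,i-1)$ and $(y,i)$, for $1\leq i\leq 2k-1$;
\item an edge of weight $2k+\alpha(y)$ between $(y,2k-1)$ and $(y,0)$, called the \emph{closing edge} of $y$;
\item an edge of weight $2k+1+j$ between $(y,2j-2)$ and $(y\cdot s_j,2j-1)$, for $1\leq j\leq k$.
\end{itemize}
The three edges at any vertex have different weights. Following the weights listed in \eqref{eq:generator} leads from $(y,0)$ to $(y\cdot s_j,0)$, and following them in reverse order leads from $(y,0)$ to $(y\cdot s_j^{-1},0)$.

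We call the vertices of this graph \emph{main vertices}. Subdivide each edge of weight $c$ by $c$ new vertices, called \emph{subdividing vertices}. A \emph{bud} is a new vertex with $(\Delta-1)/2$ loops that is attached to the graph by a single edge. Attach $\Delta-2$ buds to each subdividing vertex and $\Delta-3$ buds to each main vertex. The result is a connected $\Delta$-regular graph, which we denote by $Q(Y)$.

\subsection{Reading the universal covering}

The next statement says that a weak colouring cannot hide $Y$, as long as it descends to $Q(Y)$.

\begin{proposition}\label{prop:reading}
Let $p:\TT\to Q(Y)$ be the universal covering, and let $\kappa$ be a weak colouring of $\TT$ that is constant on the fibres of $p$. Let $x$ be a vertex over $(y,0)$. Then in $X(\TT,\kappa)$ we have $\alpha(x)=\alpha(y)$, and for every $s\in S^\pm$ the vertex $x\cdot s$ is defined and lies over $(y\cdot s,0)$.
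\end{proposition}
\begin{proof}
We call a vertex of $\TT$ a bud, a main vertex or a subdividing vertex according to its image in $Q(Y)$. The main point is that the tips are exactly the buds.

Let $v$ be a bud. Then $\Delta-1$ of its neighbours lie in the same fibre as $v$ and have the same colour. Since $\kappa$ is weak, the remaining neighbour, to which $v$ is attached, has another colour. Thus every bud is thin, and its mate is the vertex to which it is attached. All vertices of $M(v)$ lie in one fibre, and so do their mates. The deck transformations preserve $\kappa$, so thinness is constant on fibres. Hence $v$ is a tip.

Now let $v$ be a main or a subdividing vertex. If $\Delta\geq 5$, then at least two buds are attached to $v$. Both differ from $v$ in colour, so $v$ is not thin and is not a tip.

Let $\Delta=3$, and suppose that $v$ is a tip. We claim that $M(v)$ contains both a main vertex and a subdividing vertex. If $v$ is a main vertex, then it is thin and so has a neighbour of its own colour, which is a subdividing vertex. Suppose that $v$ is a subdividing vertex. A thin subdividing vertex has its bud as its mate, so it has the same colour as both its neighbours on the subdivided edge. All vertices of $M(v)$ are thin. Hence we can walk from $v$ along the subdivided edge without changing colour, and we reach a main vertex in at most $m$ steps. This proves the claim.

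The mate of a subdividing vertex in $M(v)$ is a bud, which is thin. The mate of a main vertex $z\in M(v)$ is a subdividing vertex that differs in colour both from $z$ and from its own bud, so it is not thin. This contradicts the definition of a tip.

So the tips are the buds. It follows that the beads are the subdividing vertices, the joints are the main vertices, and the $c$-links are the lifts of the subdivided edges of weight $c$. The weights at each main vertex are distinct. Therefore $[c]$ is defined at a main vertex exactly when it has an edge of weight $c$, and then $[c]$ moves along the lift of that edge. The assertion now follows from the construction of $Q(Y)$.
\end{proof}

\section{\bf Constant time solvability and the word problem}

\subsection{The problem of a word}

For a word $w$ we define a problem $\Pi_w$ with alphabet
\[
\Sigma=K\times\{0,\dots,|U|\}\times(\ZZ/2)^S.
\]
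A $\Sigma$-labelling of a tree $T$ is a triple $(\kappa,\chi,f)$. At a vertex $v$ we require that
\begin{description}
\item[\sf (P1)] some neighbour of $v$ differs from $v$ in the colouring $\kappa$;
\item[\sf (P2)] the pair $(\chi,f)$ satisfies {\sf (C1)} and {\sf (C2)} at the vertex $v$ of $X(T,\kappa)$.
\end{description}
By Lemma \ref{lemma:local}, these conditions depend only on the labelled ball around $v$ of radius
\[
\rho=c_1\big(\max\{|w|,\ell,1\}+1\big).
\]
Let $\mathcal C$ consist of the labellings of $B_\rho$ that satisfy them at the root. The problem $\Pi_w=(\Sigma,\rho,\mathcal C)$ can be computed from $S$, $R$ and $w$.

\begin{theorem}\label{th:main}
Let $\Delta\geq 3$ be odd, let $\Gamma=\langle S\mid R\rangle$ be as above, and let $w$ be a word.
\begin{enumerate}
\item The problem $\Pi_w$ is solvable in $O(\log^* n)$ rounds.
\item If $w=1$ in $\Gamma$, then $\Pi_w$ is solvable in $O(1)$ rounds.
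\item If $\Pi_w$ is solvable in $t$ rounds for all $n$, then $w\in\Rel_{t+\ell}$.
\end{enumerate}
Consequently, $\Pi_w$ has complexity $O(1)$ if $w=1$ in $\Gamma$, and complexity $\Theta(\log^* n)$ otherwise.
\end{theorem}
\begin{proof}
(1) Let $\kappa$ be a proper colouring by $\Delta+1$ elements of $K$, and put $\chi=0$ and $f=0$. Then {\sf (P1)} holds. There are no thin vertices, hence no tips, no beads and no links. So every vertex of $X(T,\kappa)$ is an anchor, and {\sf (P2)} holds.

(2) Find a weak colouring $\kappa$ by Lemma \ref{lemma:weak}, and apply the procedure of Proposition \ref{prop:existence} to $X(T,\kappa)$. By Lemma \ref{lemma:local}, the part of $X(T,\kappa)$ within distance $d$ of a vertex is determined by the coloured ball of radius $c_1(d+1)$ in $T$. So this takes a constant number of rounds. Condition {\sf (P1)} holds at all vertices of degree $\Delta$, and {\sf (P2)} holds everywhere.

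(3) Put $D=t+\ell$ and $Y=Y_D$, and suppose that $w\notin\Rel_D$. We first decorate $Q(Y)$. Let $Y'$ be the same $S$-digraph marked by $\alpha=0$, and let $Z$ be the complete $S$-digraph with one vertex $z$, also marked by $\alpha=0$. Then $Q(Y')$ is a covering of $Q(Z)$. Choose a decoration of $Q(Z)$ and lift it to $Q(Y')$. The graph $Q(Y)$ is obtained from $Q(Y')$ by replacing the subdivided closing edge of $o$, together with its buds, by a longer one. Keep the decoration on the rest of the graph and extend it arbitrarily to the new part.

Let $p:\TT\to Q(Y)$ be the universal covering, and let $(\kappa,\chi,f)$ be the solution of $\Pi_w$ given by Corollary \ref{cor:descent}. It is constant on the fibres of $p$. For $y\in Y$ we write $\chi(y)$ and $f(y,s)$ for its values on the fibre over $(y,0)$.

By {\sf (P1)} the colouring $\kappa$ is weak, so Proposition \ref{prop:reading} applies. Thus a vertex $x$ of $X(\TT,\kappa)$ over $(y,0)$ is a source, an anchor or calm exactly when $y$ is so in $Y$. If it is not an anchor, then $\partial f(x)=\partial f(y)$. Therefore {\sf (P2)} shows that $(\chi,f)$ is a certificate for $w$ on $Y$.

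If $\dist(o,y)>t$, then no walk of length at most $t$ from $(y,0)$ in $Q(Y)$ meets the replaced edge. Hence the decorated ball of radius $t$ around a lift of $(y,0)$ is isomorphic to the decorated ball of radius $t$ around a lift of $(z,0)$ in the universal covering of $Q(Z)$. This ball does not depend on $y$. By Corollary \ref{cor:descent}, $\chi$ is constant on $\{y\mid\dist(o,y)>t\}$, which contradicts Proposition \ref{prop:obstruction}.

Finally, if $w\neq 1$ in $\Gamma$, then (3) and \eqref{eq:filtration} show that $\Pi_w$ is not solvable in $O(1)$ rounds. By \cite{GRB} it is then not solvable in $o(\log^* n)$ rounds.
\end{proof}

\subsection{Undecidability}

We use the Novikov--Boone theorem in the following form \cite[Ch.~12]{Rotman}. There are a finite presentation $\langle S\mid R\rangle$ and a computable map from Turing machines to words such that a machine halts on the empty input if and only if its word is trivial in the group.

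\begin{coroll}\end{coroll}
\begin{corollary}\label{cor:undecidable}
Let $\Delta\geq 3$ be odd, and consider locally checkable problems without input on $\Delta$-regular trees.
\begin{enumerate}
\item The set of problems solvable in $O(1)$ rounds is $\Sigma^0_1$-complete.
\item No algorithm decides whether a problem has complexity $O(1)$ or $\Theta(\log^* n)$, even when one of the two is known to hold.
\item There is no computable function $b$ such that every problem $\Pi$ solvable in $O(1)$ rounds is solvable in $b(\Pi)$ rounds.
\end{enumerate}
\end{corollary}
\begin{proof}
The set in (1) is recursively enumerable by Proposition \ref{prop:rule}. Theorem \ref{th:main} and the Novikov--Boone theorem reduce the halting problem to it, using only problems of the two complexities in (2). This proves (1) and (2). If $b$ existed, we could decide membership in the set by applying Proposition \ref{prop:rule} with $t=b(\Pi)$.
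\end{proof}

\begin{remark}
Undecidability passes to the class of all trees of maximal degree at most $\Delta'$, for any $\Delta'\geq 3$, with or without inputs. Take $\Delta=3$, and impose the conditions of $\Pi_w$ only at those vertices within distance $\rho$ of which no vertex has degree greater than $3$. The algorithms in the proof of Theorem \ref{th:main} can be run on the forest spanned by the vertices of degree at most $3$. The lower bound uses only trees of maximal degree $3$, on which the problem is unchanged.
\end{remark}

\subsection{Node and edge constraints}

A problem in \emph{node--edge form} asks for a labelling of half-edges. It lists the multisets of $\Delta$ labels allowed at a vertex of degree $\Delta$ and the pairs of labels allowed on an edge. The translation into this form on trees is standard, and we recall it.

\begin{corollary}
For odd $\Delta\geq 3$, constant time solvability is undecidable for problems in node--edge form on $\Delta$-regular trees.
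\end{corollary}
\begin{proof}
Let $\Pi=(\Sigma,\rho,\mathcal C)$. A \emph{branch} is an isomorphism class of $\Sigma$-labelled complete rooted $(\Delta-1)$-ary trees of depth $\rho$. For a branch $A$, let $A'$ be its truncation to depth $\rho-1$. The labels of the new problem are the ordered pairs of branches. On an edge we allow the pairs $(A,E),(E,A)$. At a vertex we allow $(A_1,E_1),\dots,(A_\Delta,E_\Delta)$ if there is $\sigma\in\Sigma$ with two properties:
\begin{itemize}
\item each $A_i$ consists of a root labelled $\sigma$ with the trees $E'_j$, $j\neq i$, attached;
\item the root labelled $\sigma$ with all the trees $E'_j$ attached belongs to $\mathcal C$.
\end{itemize}

A solution of $\Pi$ on $\TT$ gives a solution of the new problem: label each half-edge by the branches on the near and far sides of its edge. Conversely, given a solution of the new problem, label each vertex by its element $\sigma$. Induction on the depth shows that the recorded branches are the actual ones, so this is a solution of $\Pi$. Both translations look only a bounded distance. Proposition \ref{prop:rule} holds for labellings of half-edges with the same proof. Hence one of the two problems is solvable in $O(1)$ rounds if and only if the other is, and Corollary \ref{cor:undecidable} applies.
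\end{proof}

\subsection{Examples}

The first example shows that Theorem \ref{th:main}(3) gives explicit lower bounds for the constant.

\begin{example}
Let $S=\{a,b\}$, and let $R$ consist of $aba^{-1}b^{-1}$ and its inverse. Then $\Gamma=\ZZ^2$ and we can take $\ell=4$. For $q\geq1$, the word $w=a^qb^qa^{-q}b^{-q}$ is trivial in $\Gamma$, so $\Pi_w$ is solvable in constant time. A word $uru^{-1}$ traces a loop in the plane that winds only around the unit square whose lower left corner is the image of $u$. The loop of $w$ winds around the square with lower left corner $(q-1,q-1)$. Hence $w\notin\Rel_D$ for $D<2q-2$, and $\Pi_w$ needs at least $2q-6$ rounds.
\end{example}

The second example relates the problems $\Pi_w$ to the fundamental groups of \cite{DIMZ}.

\begin{example}
Let $G$ be a group with a finite non-empty generating set $S\subseteq G\setminus\{1\}$, and let $l\geq 1$. Let $R$ consist of all words $uv^{-1}$ that are trivial in $G$, where $u$ and $v$ are positive words of length at most $l$. By \cite[\S 4]{DIMZ}, the digraph $\Cay(\Gamma,S)$ is the universal $l$-covering of $\Cay(G,S)$, and the $l$-fundamental group $\pi_1^l(\Cay(G,S))$ is the kernel of $\Gamma\to G$. A word $w$ that is trivial in $G$ describes a closed walk in $\Cay(G,S)$. By Theorem \ref{th:main}, the problem $\Pi_w$ is solvable in constant time if and only if this walk is trivial in $\pi_1^l(\Cay(G,S))$.
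\end{example}

\end{document}
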